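\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\sd}{\mathbin{\triangle}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{example*}{Example}

\title{Maximum $t$-Matchings without Complete Multipartite Subgraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for every fixed $t\ge 3$, a largest $t$-matching containing no $K_{t+1}$, or no $K_{t,t}$, can be found in polynomial time in an arbitrary graph. More generally, one may forbid any family of $t$-regular complete multipartite subgraphs whose parts do not have size two, subject to one restriction when $t=3$. The proof combines a one-sided exchange property for degree vectors with an oracle algorithm for $\Delta$-matroid parity.
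\end{abstract}

\maketitle

A \emph{$t$-matching} in a graph is a set of edges meeting every vertex at most $t$ times. A largest one can be computed by reduction to ordinary matchings. The problem becomes much harder once some $t$-regular subgraphs are forbidden. For $t=2$ the connected ones are cycles, and forbidding short cycles gives relaxations of the Hamilton cycle problem. Forbidding all cycles of length at most five is NP-hard \cite{CP}. Forbidding triangles is tractable \cite{Har}; see \cite{WTF} for recent work with weights.

For larger $t$, the triangle and the square are replaced by $K_{t+1}$ and $K_{t,t}$, and more generally by $t$-regular complete multipartite graphs. In bipartite graphs, $K_{t,t}$-free $t$-matchings are well understood through the work of Frank \cite{Frank}, Makai \cite{Makai} and Pap \cite{Pap}. In graphs of maximum degree at most $t+1$, B\'erczi and V\'egh \cite{BV} handled $K_{t+1}$ and $K_{t,t}$, and Kobayashi and Yin \cite{KY} handled the other complete multipartite graphs. Iwamasa, Kobayashi and Takazawa \cite{IKT} gave polynomial algorithms, for fixed $t$, when the forbidden subgraphs are pairwise edge-disjoint and when the maximum degree is at most $2t-1$. They record the problem in general graphs as open. To our knowledge theirs are the strongest earlier results for $t\ge3$ outside bipartite graphs, and the general problem was open even for $K_4$ and $K_{3,3}$.

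The connection with $\Delta$-matroids is that degree vectors of restricted $t$-matchings satisfy an exchange axiom \cite{KST,KY}. A similar axiom appears in the work of Cheung, Chin, Liu and Vinzant \cite{CCLV}. They treat a $\Delta$-matroid as a $0$-$1$ polytope whose edges have length at most two, and enlarge the theory by giving up strong exchange, in which two bases move at once. Our exchange for subgraphs is also one-sided: one subgraph takes a step of length two toward another, which stays put. This weaker property is robust enough to hold for subgraphs that are not $t$-matchings and that contain forbidden subgraphs, and our algorithm works with those. We do not need the results of \cite{CCLV} on valuations.

\begin{example*}
Let $t=3$ and forbid the complete graph $K$ on $a,b,c,d$. Suppose $x$ contains $K-ab$ and has degree two at $a$, while $y$ contains $K-cd$ and an edge $cc'$ leaving $K$. The only edge of $y$ that $x$ can add at $a$ is $ab$, and this creates $K$. Instead, $x$ can replace $bc$ by $ab$, which moves the deficiency to $c$, and then add $cc'$. This move discards an edge common to $x$ and $y$, so $y$ cannot make the opposite move.
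\end{example*}

Fix $t\ge3$ and let $G$ be a simple graph. We call a family $\cK$ of $t$-regular complete multipartite subgraphs of $G$ \emph{admissible} if no member has parts of size two and, in case $t=3$, it contains either all copies of $K_{3,3}$ in $G$ or none. A subgraph is \emph{$\cK$-free} if it contains no member of $\cK$. We prove the following.

\begin{itemize}
\item For every admissible $\cK$, a maximum $\cK$-free $t$-matching can be found in polynomial time (Theorem~\ref{thm:main}). This settles the $K_{t+1}$-free problem, the $K_{t,t}$-free problem and their combination for all $t\ge 3$. For odd $t\ge5$ every family is admissible, so the problem of \cite{IKT} is settled in full for these $t$.

\item The optimum is unchanged if $\cK$ is replaced by a suitable subfamily that splits into edge-disjoint pieces, the members of each piece having a vertex in common (Corollary~\ref{cor:structure}).

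\item Kazda, Kolmogorov and Rol\'inek \cite{KKR} solved edge constraint problems for even $\Delta$-matroids given by lists. We give a version for $\Delta$-matroids given by a parity oracle (Theorem~\ref{thm:oracle}), since ours may have exponentially many bases.
\end{itemize}

We do not solve the case of parts of size two, which includes square-free $2$-matchings. Section~\ref{sec:two} shows where the argument stops.

Several ingredients have precedents. The shift in the example is the basic move in the jump system arguments of \cite{KST,KY}. Replacing a forbidden subgraph by a $\Delta$-matroid constraint is the method of \cite{BK,IKT}. Section~\ref{sec:oracle} is a blossom algorithm in the line of \cite{Edmonds,KKR}. Keeping one witness for each vertex that can be left deficient goes back to the matching algorithm of Lov\'asz and Plummer \cite{LP}.

\section{A one-sided exchange property}

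Throughout, $t\ge3$ is fixed and $\cK$ is admissible. Let $\Gamma$ be a loopless multigraph containing $G$ as an induced subgraph. We identify a subgraph $x$ of $\Gamma$ with its edge set, write $\deg_x$ for its degree vector, and let $\cK(x)$ be the set of members of $\cK$ contained in $x$. We write $e_v$ for the unit vector at $v$.

A vertex of $G$ is \emph{overloaded} in $x$ if its degree exceeds $t$. The \emph{overload} of $x$ is $\sum_{v\in V(G)}\max(0,\deg_x(v)-t)$. If a member of $\cK(x)$ passes through a vertex that is not overloaded, it contains every edge of $x$ at that vertex. Nonadjacent vertices of a complete multipartite graph lie in the same part. In particular,
\begin{equation}\label{eq:dominate}
\text{for $K\in\cK$ and $v\in V(K)$, every edge of $K$ has an end adjacent to $v$ in $K$.}
\end{equation}

\begin{lemma}\label{lem:two}
Let $L,L'$ be distinct members of $\cK(x)$ through a vertex $v$ with $\deg_x(v)=t$.
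\begin{enumerate}
\item If $V(L)=V(L')$, then at least four vertices are overloaded in $x$.
\item The set $W=V(L')\setminus V(L)$ lies in the part of $v$ in $L'$, and every neighbor of $v$ has degree at least $t+|W|$ in $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), each vertex meets as many edges of $L\setminus L'$ as of $L'\setminus L$. So $L\sd L'$ contains an alternating closed trail. Since $G$ is simple, this trail has at least four vertices, and all of them are overloaded.

For (2), the vertex $v$ has the same neighbors in $L$ and $L'$, so it has none in $W$. Hence $W$ lies in its part of $L'$. Each neighbor of $v$ therefore has $|W|$ edges to $W$ besides its $t$ edges in $L$.
\end{proof}

A \emph{step} from one integer vector toward another changes one coordinate by one so as to bring the vectors closer.

\begin{proposition}\label{prop:exchange}
Let $x,y$ be subgraphs of $\Gamma$. Suppose that $x$ has overload at most two, and that every vertex overloaded in $x$ has degree at most $t$ in $y$ and lies in no member of $\cK(x)\cup\cK(y)$. Let $\delta$ be obtained from $\deg_x$ by a step toward $\deg_y$ that does not raise a vertex of $G$ above $t$.

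Then one can find in polynomial time a subgraph $x'\subseteq x\cup y$ such that $\cK(x')\subseteq \cK(x)\cup\cK(y)$ and $\deg_{x'}$ is obtained from $\delta$ by a step toward $\deg_y$.
\end{proposition}

\begin{proof}
Let $X=\{v\in V(G):\delta(v)>t\}$. These vertices are overloaded in $x$, so $|X|\le 2$ and $\delta(v)>\deg_y(v)$ on $X$. Call a member of $\cK$ \emph{new} if it is not in $\cK(x)\cup\cK(y)$.

We maintain a subgraph $w\subseteq x\cup y$ that contains no new member and has $\deg_w=\delta\pm e_a$ for some vertex $a$. Initially $w=x$. Each round either ends the proof or decreases $|w\sd y|$.

Suppose $\deg_w=\delta+e_a$. If $\delta(a)<\deg_y(a)$, take $x'=w$. Otherwise delete an edge of $w\setminus y$ at $a$ and continue.

Now suppose $\deg_w=\delta-e_a$. If $\delta(a)>\deg_y(a)$, take $x'=w$. Otherwise $a\notin X$, and there is an edge $ab\in y\setminus w$. If $w+ab$ contains no new member, continue with $w+ab$. So assume it contains a new member $L$. Then $ab\in L$, and $a$ has degree $t$ in $w+ab$.

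We claim that $L$ is the only member of $\cK(w+ab)$ through $a$. Let $L'$ be another. Only vertices of $X\cup\{b\}$ can be overloaded in $w+ab$. By Lemma~\ref{lem:two}, the vertex sets of $L$ and $L'$ differ and all neighbors of $a$ are overloaded. So $t=3$, these neighbors are $b$ and two vertices forming $X$, and the latter have degree four. By Lemma~\ref{lem:two}(2), each of $L,L'$ has at most one vertex outside the other. Members of $\cK$ have four or six vertices, so $L'$ has exactly one vertex $v$ outside $L$. It lies in the part of $a$, so both graphs are copies of $K_{3,3}$. Replacing $a$ by $v$ in $L$ gives a $K_{3,3}$ in $w$ passing through $X$. By admissibility it belongs to $\cK$, and it is not new. This contradicts the hypothesis and proves the claim.

Let $B$ be the part of $b$ in $L$. For $c\in V(L)\setminus B$, put $w_c=w+ab-bc$, so that $w_a=w$. Then $\deg_{w_c}=\delta-e_c$, and by the claim $w_c$ contains no new member. If $\delta(c)>\deg_y(c)$ for some such $c$, take $x'=w_c$.

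Otherwise every $c\in V(L)\setminus B$ lies outside $X$ and satisfies $t=\delta(c)\le\deg_y(c)$. Every edge of $L$ meets $V(L)\setminus B$, and $L\not\subseteq y$. So some such $c$ misses an edge of $L$ in $y$, and therefore has an edge $cc'\in y\setminus L$. This edge is not in $w_c$. Put $w'=w_c+cc'$. Then $\deg_{w'}=\delta+e_{c'}$ and $|w'\sd y|<|w\sd y|$. If $w'$ contains no new member, continue with $w'$.

Suppose finally that $w'$ contains a new member $L'$. It contains $cc'$, hence all edges of $w'$ at $c$, hence the $t-1$ neighbors of $c$ in $L$ other than $b$. Call a vertex of $L$ \emph{full} if it is not in $X\cup\{b,c,c'\}$. The edges of $w'$ at a full vertex are exactly its edges in $L$, so they all belong to $L'$ if the vertex does.

If $L$ is a complete graph, then $c'\notin V(L)$. The $t-1\ge2$ vertices of $V(L)\setminus\{b,c\}$ are then full. They are adjacent in $L'$ to each other but not to $c'$, which is impossible.

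So the part $C$ of $c$ in $L$ has at least three vertices. Let $c_2\in C\setminus\{c,c'\}$, which is full. If $c_2$ were in $L'$, then $bc_2$ would be an edge of $L'$ with neither end adjacent to $c$, contrary to \eqref{eq:dominate}. So $L'$ avoids $C\setminus\{c,c'\}$. The $t-1$ neighbors of $c$ in $L$ other than $b$ lie in $L'$ and are adjacent in $L$ to $c_2$. They are therefore not full, so they lie in $X$.

Thus $t=3$, $L$ is a $K_{3,3}$, and $X=B\setminus\{b\}=\{u_1,u_2\}$, each $u_i$ having exactly one edge of $w'$ outside $L$. For $u_1$ to have three neighbors in $L'$, we need $c'\in C$ and $c'u_1\in L'$. Then $L'$ contains a triangle, so it is the $K_4$ on $c,c',u_1,u_2$. Hence $x'=w'-c'u_1$ contains no new member. Its degree vector is $\delta-e_{u_1}$, as required.
\end{proof}

\section{$\Delta$-matroid parity with an oracle}\label{sec:oracle}

For $x\in\{0,1\}^Z$ and $h\in Z$, let $x\oplus h$ be $x$ with coordinate $h$ flipped. Let $x\sd y$ be the set of coordinates where $x$ and $y$ differ. A nonempty set $D\subseteq\{0,1\}^Z$ is an \emph{even $\Delta$-matroid} if for all $x,y\in D$ and $h\in x\sd y$ there is $g\in x\sd y$, $g\ne h$, with $x\oplus h\oplus g\in D$. Products of even $\Delta$-matroids are even $\Delta$-matroids. We use three standard facts.
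\begin{itemize}
\item[(D1)] The element $g$ can be chosen so that $y\oplus h\oplus g\in D$ as well \cite{Wenzel}.
\item[(D2)] For any $\omega\in\{0,1\}^Z$, the subsets of $Z$ on which some member of $D$ agrees with $\omega$ are the independent sets of a matroid \cite{Bouchet}.
\item[(D3)] Partition $Z$ into groups, and record for each member of $D$ only the parity of its sum on each group. The result is an even $\Delta$-matroid. This is a case of the composition theorem of \cite{BC}.
\end{itemize}
A \emph{parity oracle} for $D$ takes a partition of $Z$ and a parity for each group. It returns a member of $D$ with these parities or reports that there is none.

For a point $\gamma=x\oplus h$ with $x\in D$, put $C(\gamma)=\{g\in Z:\gamma\oplus g\in D\}$.

\begin{lemma}\label{lem:circuit}
Let $\gamma,\gamma'$ be two such points.
\begin{enumerate}
\item No member of $D$ agrees with $\gamma$ on all of $C(\gamma)$.
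\item If $\gamma'$ agrees with $\gamma$ on $C(\gamma)$, then $C(\gamma')=C(\gamma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\gamma=x\oplus h$, so $h\in C(\gamma)$. If $y\in D$ agrees with $\gamma$ at $h$, the exchange axiom gives $g\in C(\gamma)$ at which they differ. This proves (1). For (2), if $\gamma'\oplus g\in D$ then $g\in C(\gamma)$ by (1). So $C(\gamma')\subseteq C(\gamma)$, and we may now exchange the roles of the two points.
\end{proof}

Let $D=D_1\times\dots\times D_m$, where $D_i$ is an even $\Delta$-matroid on $Z_i$. Suppose $Z=\bigsqcup_i Z_i$ is also partitioned into \emph{blocks}, each with a prescribed parity. A member of $D$ \emph{violates} a block if its sum there has the other parity. A \emph{solution} is a member of $D$ violating no block.

\begin{theorem}\label{thm:oracle}
Given parity oracles for the $D_i$ and a member $x\in D$ violating exactly two blocks, one can find a solution or decide that none exists in time polynomial in $|Z|$.
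\end{theorem}

\begin{proof}
By (D3), we may replace the elements of $Z_i$ lying in a common block by their parity. The oracles serve for the new $\Delta$-matroids and pull solutions back. So assume each block meets each $Z_i$ at most once. For $y\in D$, the elements of $C(y\oplus h)$ lie in the same $Z_i$ as $h$, hence in distinct blocks.

Let $B_*$ be one of the blocks violated by $x$. A \emph{state} is a member of $D$ that agrees with $x$ on $B_*$ and violates exactly one other block, called \emph{its} block. A \emph{conflict} is a pair of states that have the same block and differ on it. Its \emph{size} is the distance between the two states.

\emph{Searching.} We store at most one state for each block, starting with $x$, and call a block \emph{reached} once it has a stored state. For each stored state $y$, each $h$ in its block and each $g\in C(y\oplus h)\setminus\{h\}$, consider $y\oplus h\oplus g$. If $g\in B_*$, this is a solution. Otherwise it is a state. We store it if its block is not yet reached, and otherwise check whether it is in conflict with the stored state.

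Suppose this ends with no solution and no conflict. For any point $y$, let $H(y)$ be the set of elements $h$ of reached blocks at which $y$ differs from the stored state of the block of $h$. By (D2), the subsets of the sets $H(y)$ with $y\in D$ are the independent sets of a matroid on the union of the reached blocks.

Let $y$ be stored and let $h$ lie in its block. Since there is no conflict, $C(y\oplus h)\subseteq H(y\oplus h)=H(y)\cup\{h\}$. By Lemma~\ref{lem:circuit}(1), this set is dependent, so $H(y)$ spans $h$. If $y'=y\oplus h\oplus g$ was stored, then $H(y')=(H(y)\cup\{h\})\setminus\{g\}$ has the same span as $H(y)$. So all stored states give the same span, and it contains every element. Hence $H(x)$ is a basis.

The chain of stored states leading from $x$ to another reached block changes that block only in its last move, and in one element. So $|H(x)|$ is one less than the number of reached blocks. But for a solution $z$, the independent set $H(z)$ would meet every reached block. Thus there is no solution.

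\emph{Reducing a conflict.} Let $(x_0,\bar x_0)$ be a conflict, and put $S=x_0\sd\bar x_0$. Write $\bar y$ for $y$ with all of $S$ flipped. The set $S$ meets every block in an even number of elements and avoids $B_*$.

We construct states $x_i$, with blocks $B_i$, such that each $\bar x_i$ is also a state. Choose $u_i\in B_i\cap S$, with $u_i\ne w_i$ if $i\ge1$. By (D1), there is $w_{i+1}\in S\setminus\{u_i\}$ such that $x_{i+1}=x_i\oplus u_i\oplus w_{i+1}$ and $\bar x_{i+1}$ both lie in $D$. Stop at the first repetition $B_j=B_i$ with $i<j$. Then $j\ge i+2$, and $x_j$ differs from $x_i$ on $B_{i+1}$.

If $w_j=u_i$, then $(x_j,\bar x_i)$ is a smaller conflict. If $w_j\ne u_i$, then $(x_i,x_j)$ is a conflict, and it is smaller unless $x_j=\bar x_i$. Whenever we find a smaller conflict, we start again with it. In the remaining case, $S$ lies in $B_i\cup\dots\cup B_{j-1}$, so $i=0$. With $k=j\ge2$, we have
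\[
S=\{u_0,w_1,u_1,w_2,\dots,u_{k-1},w_k\}.
\]
Put $x_{i+k}=\bar x_i$. Read the indices of $x_i$ modulo $2k$ and those of $u_i,w_i,B_i$ modulo $k$. Let $U=B_0\cup\dots\cup B_{k-1}$.

Suppose $C(x_i\oplus u_i)$ contains an element $g\in U$ other than $u_i$ and $w_{i+1}$. Say $g\in B_l$ with $i<l<i+k$, and let $y=x_i\oplus u_i\oplus g$. If $g\ne w_l$, then $(y,x_l)$ is a conflict of size at most $2(l-i)<2k$. If $g=w_l$, then $l>i+1$, and $y\sd x_l$ is a nonempty subset of $S\setminus B_l$. So $(y,\bar x_l)$ is a smaller conflict. After at most $|Z|$ restarts we therefore have
\begin{equation}\label{eq:chordless}
C(x_i\oplus u_i)\cap U=\{u_i,w_{i+1}\}\qquad\text{for all } i.
\end{equation}

\emph{Merging.} Replace $B_0,\dots,B_{k-1}$ by the single block $U$, prescribing the sum of their parities. The new instance has fewer blocks, and $x_0$ violates exactly two of them. Solve it recursively. If it has no solution, neither does the old one. Otherwise let $z\in D$ solve it. We convert $z$ into a solution of the old instance.

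We maintain $y\in D$ that agrees with $x_0$ on $U$ and violates only $B_0$ and one block $B'$ outside $U$. We also require:
\begin{itemize}
\item[$(*)$] an assignment to $U$ is completed to a member of $D$ by the values of $y$ outside $U$ if and only if it is completed by those of $x_0$.
\end{itemize}
Initially $y=x_0$. Since $z$ satisfies $B'$, there is $h\in B'\cap(y\sd z)$.

If $C(y\oplus h)$ avoids $U$, use the exchange axiom to replace $y$ by some $y\oplus h\oplus g$ closer to $z$. By Lemma~\ref{lem:circuit}(2), applied in both directions, $(*)$ is preserved. So after at most $|Z|$ rounds, $C(y\oplus h)$ contains some $g\in U$.

Let $y_i$ agree with $x_i$ on $U$ and with $y$ elsewhere, and put $\gamma_i=y_i\oplus u_i$. By $(*)$ and \eqref{eq:chordless}, we have $y_i\in D$ and $C(\gamma_i)\cap U=\{u_i,w_{i+1}\}$. If $h\in C(\gamma_i)$ for some $i$, then $\gamma_i\oplus h$ is a solution. Assume this never happens.

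Then $C(y\oplus h)$ avoids $S$. Indeed, let $s\in\{u_i,w_{i+1}\}$. On this pair, $y\oplus s$ agrees with $\gamma_i$ or with $\gamma_{i+k}$, and it agrees with both outside $U$. So $y\oplus s\oplus h\notin D$ by Lemma~\ref{lem:circuit}(1).

Let $B_l$ be the block of $g$. Since $y_l$ differs from $y$ only on $S$, Lemma~\ref{lem:circuit}(2) gives $g\in C(y_l\oplus h)$. Thus $y_l\oplus h\oplus g$ is a solution.

Each level of the recursion takes polynomial time and makes at most one recursive call, so the theorem follows.
\end{proof}

\section{Bouquets of forbidden subgraphs}

A \emph{bouquet} is a subfamily of $\cK$ whose members have a vertex in common. Several bouquets are \emph{separated} if no edge lies in members of two different ones.

Let $\cB$ be a bouquet, and let $E(\cB)$ be the union of its members. Give each vertex of $E(\cB)$ a set of $t$ Boolean coordinates, called its \emph{slots}. Let $D(\cB)$ consist of the assignments to the slots for which some $\cB$-free subgraph of $E(\cB)$ has, at every vertex, degree equal to the number of ones there.

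\begin{lemma}\label{lem:bouquet}
The set $D(\cB)$ is an even $\Delta$-matroid, and it has a polynomial-time parity oracle.
\end{lemma}

\begin{proof}
Let $\alpha,\beta\in D(\cB)$ be realized by subgraphs $x,y$, and let $h\in\alpha\sd\beta$ be a slot of $v$. If another slot of $v$ differs in the opposite direction, flip both. Otherwise flipping $h$ is a step from $\deg_x$ toward $\deg_y$. Since $x$ has no overload, Proposition~\ref{prop:exchange} gives a $\cB$-free subgraph realizing a second step. That step is made by flipping a further slot of $\alpha\sd\beta$.

For the oracle, let $q$ be a common vertex of $\cB$. By \eqref{eq:dominate}, whether a $t$-matching $x\subseteq E(\cB)$ is $\cB$-free depends only on its edges meeting the neighbors of $q$ in $x$. There are at most $t^2$ such edges. We try every $\cB$-free choice for them, and allow no other edges at $q$ or at its chosen neighbors.

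To complete a choice, add a node for each group of slots, and make each slot an edge from its vertex to its group. Selecting this edge means that the slot is zero. We need a subgraph in which each original vertex has degree exactly $t$, counting the edges already chosen, and each group has degree of a prescribed parity. By \cite{Cor}, one can find in polynomial time a subgraph whose degrees lie in prescribed sets, provided that no set skips two consecutive values between its least and greatest elements. That is the case here.
\end{proof}

Let $f$ be a nonnegative integer vector on $V(\Gamma)$ with $f=t$ on $V(G)$. A \emph{near-factor missing $v$} is a subgraph with degree vector $f-e_v$.

\begin{proposition}\label{prop:relaxed}
Suppose we are given separated bouquets and a near-factor missing $r$ that contains none of their members. For any vertex $\tau\ne r$ with $f(\tau)\ge1$, one can find in polynomial time a near-factor missing $\tau$ that contains none of their members, or decide that there is none.
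\end{proposition}

\begin{proof}
We build an instance of Theorem~\ref{thm:oracle}. Each bouquet $\cB$ contributes $D(\cB)$. Each vertex $v$ contributes a set of coordinates consisting of one for each edge at $v$ outside the bouquets, and a copy of each slot of $v$ in each bouquet. Its $\Delta$-matroid requires exactly $(f-e_\tau)(v)$ ones among these. A parity oracle for this constraint is again a case of \cite{Cor}.

The blocks have size two and even parity. They pair the two coordinates of an edge, and each slot with its copy. Since the bouquets are separated, solutions describe exactly the desired near-factors.

If the given near-factor uses every edge at $r$, the answer is no. Otherwise encode it, then switch on one more coordinate at $r$ and switch off one at $\tau$. The result violates exactly two blocks, so the theorem applies.
\end{proof}

\section{The algorithm}

The forbidden subgraphs need not form separated bouquets. We will enforce only a subfamily that does, and show that the other members can be removed from any resulting subgraph while still making progress.

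\begin{theorem}\label{thm:main}
Fix $t\ge3$. Given a simple graph $G$ and an admissible family $\cK$, a maximum $\cK$-free $t$-matching of $G$ can be found in polynomial time.
\end{theorem}

\subsection{Near-factors and spare triangles}

Let $n=|V(G)|$, and let $M$ be a $\cK$-free $t$-matching with $k$ edges. It suffices to find one with $k+1$ edges or show that none exists. We may assume $tn-2k\ge2$. Choose vertices $r,r'$, possibly equal, such that $\deg_M+e_r+e_{r'}\le t$ everywhere.

Form $\Gamma_0$ from $G$ by adding a vertex $\infty$, joined to every vertex of $G$ by $t$ parallel edges, and a vertex $\tau$ joined only to $r'$. Put
\[
f(\infty)=tn-2k-2,\qquad f(\tau)=1,\qquad f(v)=t\ \text{ for } v\in V(G).
\]
Adding $\tau r'$ and suitable edges at $\infty$ to $M$ gives a $\cK$-free near-factor missing $r$. The restrictions to $G$ of the near-factors missing $\tau$ are exactly the $t$-matchings with $k+1$ edges. So we seek a $\cK$-free near-factor missing $\tau$.

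Along the way we enlarge the graph. To add a \emph{spare triangle} at $c\in V(G)$, add two vertices $c_1,c_2$ with $f(c_1)=f(c_2)=1$ and the edges $cc_1,cc_2,c_1c_2$. Old subgraphs are extended by the edge $c_1c_2$. \emph{Switching on} the triangle means replacing $c_1c_2$ by the other two edges, which raises the degree of $c$ by two. A \emph{surplus at $c$} is a subgraph with degree vector $f+e_c$.

\begin{lemma}\label{lem:lift}
Let $\Gamma$ be $\Gamma_0$ with some spare triangles, and suppose we are given a $\cK$-free surplus at $c\in V(G)$ in $\Gamma$. Let $\Gamma'$ be $\Gamma$ with a spare triangle added at $c$. From a $\cK$-free near-factor of $\Gamma'$ missing $\tau$, one can compute such a near-factor of $\Gamma$ in polynomial time.
\end{lemma}

\begin{proof}
Let $y$ be the restriction to $\Gamma$ of the given near-factor. If the triangle was not switched on, $y$ is as required. Otherwise $\deg_y=f-e_\tau-2e_c$.

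Delete $\tau r'$ from the surplus to obtain $x$, with $\deg_x=f+e_c-e_\tau-e_{r'}$. If $r'=c$, then $x$ is as required. Otherwise apply Proposition~\ref{prop:exchange} to $x$ and $y$, with first step raising $r'$. The second step can only lower $c$, which gives degree vector $f-e_\tau$.
\end{proof}

\subsection{Guarded subgraphs}

The algorithm maintains the following data:
\begin{itemize}
\item a set $\Lambda\subseteq V(G)$, and the graph $\Gamma$ obtained from $\Gamma_0$ by adding a spare triangle at each vertex of $\Lambda$;
\item a set $O\subseteq V(\Gamma)\setminus\{\tau\}$, and for each $v\in O$ a $\cK$-free near-factor $y_v$ of $\Gamma$ missing $v$.
\end{itemize}
Initially $\Lambda=\varnothing$ and $O=\{r\}$. Put $T=(O\cap V(G))\setminus\Lambda$.

Fix a linear order on $V(G)$. If $K\in\cK$ meets $T$, its \emph{center} is its least vertex in $T$. We call $K$ \emph{guarded} if it meets $T$ and no vertex of $T$ smaller than its center is adjacent in $G$ to a vertex of $K$.

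\begin{lemma}\label{lem:separated}
Grouped by their centers, the guarded members of $\cK$ form separated bouquets.
\end{lemma}

\begin{proof}
Suppose that guarded members $K,K'$ share an edge and that the center $q$ of $K'$ is smaller than the center of $K$. By \eqref{eq:dominate}, $q$ is adjacent to an end of the shared edge. So $K$ is not guarded, a contradiction.
\end{proof}

A subgraph $z$ of $\Gamma$ is \emph{fresh} if it is either
\begin{enumerate}
\item[(a)] a near-factor missing a vertex $p\notin O$, or
\item[(b)] a surplus at a vertex $p\in T$ that lies in no member of $\cK(z)$.
\end{enumerate}
In both cases, no member of $\cK(z)$ contains $p$. So all vertices of such a member have degree exactly $t$ in $z$. The next lemma is the main step.

\begin{lemma}\label{lem:clean}
Let $z$ be fresh, and suppose that $\cK(z)$ is nonempty and has no guarded member. Then one can find in polynomial time a fresh $z'$ with $\cK(z')\subsetneq\cK(z)$.
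\end{lemma}

\begin{proof}
First suppose that some $K\in\cK(z)$ avoids $T$. Let $C$ be a cycle in $K$. Consider a vertex $c\in V(C)\cap\Lambda$. All edges of $z$ at $c$ lie in $K$, and at least one of $c_1,c_2$ has degree one in $z$. So $z$ contains $c_1c_2$.

Form $y$ from $z$ by deleting the edges of $C$ and switching on the spare triangles at $V(C)\cap\Lambda$. Then $\cK(y)\subseteq\cK(z)\setminus\{K\}$. The vector $\deg_y$ differs from $f$ only at $p$ and on $V(C)\setminus\Lambda$, where it is smaller than $f$. The vertices of $V(C)\setminus\Lambda$ are not in $T$, so they are not in $O$. Thus $\deg_y\ge f$ on $O$.

Apply Proposition~\ref{prop:exchange} to $y_r$ and $y$, with first step raising $r$. We obtain $z'$ with $\cK(z')\subseteq\cK(y)$, whose degree vector is one step from $f$ toward $\deg_y$. So $z'$ either misses a vertex outside $O$, or is a surplus at $p$ in case (b). Hence it is fresh.

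Now suppose that every member of $\cK(z)$ meets $T$. Choose $K\in\cK(z)$ with the smallest center. Since $K$ is not guarded, there is $q\in T$, smaller than this center, that is adjacent in $G$ to some $b\in V(K)$. By the choice of $K$, the vertex $q$ lies in no member of $\cK(z)$. In particular $q\notin V(K)$, and so $bq\notin z$. Choose an edge $ab$ of $K$ and put
\[
x=z-ab+bq.
\]

We claim that $\cK(x)\subseteq\cK(z)\setminus\{K\}$. A member $L\in\cK(x)\setminus\cK(z)$ would contain $bq$, hence all edges of $x$ at $b$, hence a vertex $v\in V(K)\setminus\{b\}$. Then $K$ and $L$ are distinct members of $\cK(z+bq)$ through $v$. In $z+bq$, only $b$, $q$ and $p$ can be overloaded, and of these only $b$ lies in $K$. So $v$ has degree $t$ and has a neighbor that is not overloaded. This contradicts Lemma~\ref{lem:two} and proves the claim.

The subgraph $x$ has overload at most two. Its overloaded vertices are among $q$ and $p$, which lie in no member of $\cK(x)$. So Proposition~\ref{prop:exchange} applies to $x$ and $y_q$, with first step raising $a$. After this step the degree vector is $\deg_z+e_q$, while $\deg_{y_q}=f-e_q$. The second step therefore either lowers $q$ or returns $p$ to degree $f(p)$.

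The resulting $z'$ has $\cK(z')\subseteq\cK(x)$. It either has the same degree vector as $z$ or is a surplus at $q$. Neither $p$ nor $q$ lies in a member of $\cK(z')$, so $z'$ is fresh.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We repeat the following phase. By Lemma~\ref{lem:separated} and Proposition~\ref{prop:relaxed}, starting from $y_r$, we look for a near-factor of $\Gamma$ that misses $\tau$ and contains no guarded member of $\cK$. If there is none, then $M$ is maximum, since a $\cK$-free $t$-matching with $k+1$ edges would extend to one.

If there is one, it is fresh because $\tau\notin O$. Applying Lemma~\ref{lem:clean} repeatedly gives a fresh $\cK$-free subgraph $z$. There are three cases.
\begin{itemize}
\item If $z$ is a near-factor missing $p\ne\tau$, add $p$ to $O$ and put $y_p=z$.
\item If $z$ is a surplus at $p\in T$, store it, add $p$ to $\Lambda$, and add a spare triangle at $p$.
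\item If $z$ is a near-factor missing $\tau$, remove the spare triangles in the reverse of the order in which they were added, using Lemma~\ref{lem:lift} and the stored surpluses. This gives a $\cK$-free $t$-matching with $k+1$ edges.
\end{itemize}

Every phase but the last enlarges $O$ or $\Lambda$. We have $|\Lambda|\le n$ and $|O|\le 3n+1$, so there are $O(n)$ phases. Members of $\cK$ have at most $2t$ vertices, so $|\cK|$ is polynomial in $n$ and each phase takes polynomial time. Starting from $M=\varnothing$, we need at most $tn/2$ augmentations.
\end{proof}

\begin{corollary}\label{cor:structure}
Every admissible $\cK$ has a subfamily $\cK'$, computable in polynomial time, which is a union of separated bouquets and for which maximum $\cK'$-free and maximum $\cK$-free $t$-matchings have the same size.
\end{corollary}

\begin{proof}
If the final $t$-matching has $tn-2k\le1$, take $\cK'=\varnothing$. Otherwise take the guarded members in the last phase, which showed that no $t$-matching with $k+1$ edges avoids them.
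\end{proof}

\section{Parts of size two}\label{sec:two}

The restriction on the size of the parts comes from Proposition~\ref{prop:exchange}. The following example shows that its analogue for squares is false once a vertex is overloaded.

\begin{example}
Take $t=2$ and forbid all squares. Let $y$ be the hexagon $q\,c_1\,b_1\,a\,b_2\,c_2$, and let $x$ be the tree with edges
\[
qa,\quad qc_1,\quad qc_2,\quad c_1b_1,\quad c_2b_2,\quad b_1v_1,\quad b_2v_2 .
\]
Both are square-free, and only $q$ is overloaded in $x$. Raise the degree of $a$. The second step must lower $q$, $v_1$ or $v_2$.

The graph $x\cup y$ is bipartite, with $\{a,c_1,c_2,v_1,v_2\}$ as one side. Lowering $q$ would make the degree sums of the two sides unequal. Lowering $v_i$ forces all three edges at $q$ together with $ab_i$ and $c_ib_i$, and so creates a square.
\end{example}

This is an obstacle to our proof, and we know of no reason for the problem itself to be hard. We expect that admissibility can be dropped.

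\begin{conjecture}
For every fixed $t\ge2$ and every family $\cK$ of $t$-regular complete multipartite subgraphs of a simple graph, a maximum $\cK$-free $t$-matching can be found in polynomial time.
\end{conjecture}

For $t=2$, this contains the square-free $2$-matching problem in general graphs.

\end{document}
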